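\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
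\newtheorem{setting}[thm]{Setting}

\begin{document}

\title[The semi-stable MMP in mixed characteristic]{On the termination of the semi-stable MMP in mixed characteristic in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Xie and Xue on semi-stable fourfolds, for dlt pairs with rational boundary, to all residue characteristics and all dimensions. Only one log resolution of the initial pair is needed. The MMP with scaling exists, and it terminates with a Mori fiber space or a good minimal model. The latter case uses the existence of good minimal models in characteristic zero in the dimension of the generic fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In mixed characteristic, the Minimal Model Program (MMP) for threefolds was established in \cite{BMP23} for residue characteristics $p>5$, and in \cite{TY20} in the semi-stable case. Hacon and Witaszek \cite{HW20} treated semi-stable fourfolds with standard coefficients and non-negative Kodaira dimension. Xie and Xue \cite[Theorem 1.1]{XX21} then proved that the MMP with scaling exists and terminates for a four-dimensional dlt pair $(X,\Delta)$ over a discrete valuation ring (DVR), provided that $\lfloor\Delta\rfloor$ contains the special fiber. Waldron completed the equicharacteristic version \cite{Wal23} and proved a cone theorem for effective fourfold pairs \cite{Wal26}. These four-dimensional results assume $p>5$ and the existence of log resolutions for all pairs birational to $X$.

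The aim of this article is to remove the restrictions on $p$ and on the dimension. Throughout, $V$ is a Dedekind domain of characteristic zero whose residue fields at maximal ideals are perfect of positive characteristic, and $K=\Frac V$. Boundaries have rational coefficients. A \emph{log resolution} of $(X,\Delta)$ is a projective birational morphism from a regular scheme such that, for every closed point $s\in\Spec V$, the exceptional locus and the preimage of $\Supp\Delta\cup X_s$ together form an snc divisor. The pair is \emph{log smooth} if the identity is a log resolution.

We use the following statement in characteristic zero.
\begin{itemize}
\item[$(\mathrm G_d)$] Every projective lc pair of dimension at most $d$ over an algebraically closed field of characteristic zero, with pseudo-effective log canonical divisor, has a good minimal model.
\end{itemize}
For $d\le3$ this is classical (see \cite{KMM94}). For all $d$ it follows from the main theorems of the recent preprints \cite{OAI26a,OAI26b}. We keep it as an explicit hypothesis.

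\begin{thm}\label{main}
Let $(X,\Delta)$ be an $n$-dimensional $\Q$-factorial dlt pair, projective and flat over $V$, which has a log resolution. Suppose that every closed fiber containing an lc center of $(X,\Delta)$ is contained in $\Supp\Delta$. Then we can run a $(K_X+\Delta)$-MMP over $V$ with scaling of an ample $\Q$-divisor, and
\begin{enumerate}
\item if $K_X+\Delta$ is pseudo-effective and $(\mathrm G_{n-1})$ holds, then every such MMP terminates with a good minimal model;
\item if $K_X+\Delta$ is not pseudo-effective, then every such MMP terminates with a Mori fiber space.
\end{enumerate}
\end{thm}

The condition on the fibers holds in the setting of \cite[Theorem 1.1]{XX21}, and it is empty for klt pairs. As in that theorem, $\lfloor\Delta\rfloor$ may have horizontal components, and neither $\Delta$ nor $K_X+\Delta$ has to be big. If the generic fiber is klt, then in place of $(\mathrm G_{n-1})$ we only need a good minimal model of the geometric generic fiber.

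The main step is a mixed characteristic analogue of the theorem of Hacon and Xu on log canonical closures \cite{HX13} (see also \cite{Bir12}).

\begin{thm}\label{fg}
Assume $(\mathrm G_{n-1})$. Let $(X,\Delta)$ be an $n$-dimensional lc pair, projective and flat over $V$, which has a log resolution. If every lc center dominates $\Spec V$, then $R(X,K_X+\Delta)$ is a finitely generated $V$-algebra.
\end{thm}

A strictly semi-stable scheme is log smooth, so no resolution hypothesis remains in the following special case.

\begin{cor}\label{ss}
Let $X$ be a strictly semi-stable projective $V$-variety of relative dimension $d$, and assume $(\mathrm G_d)$. Then we can run a $K_X$-MMP over $V$ which terminates with a good minimal model or a Mori fiber space. In particular, this holds unconditionally for fourfolds in every residue characteristic.
\end{cor}

We do not treat real boundaries, which are allowed in \cite{XX21}, nor the termination of MMPs without scaling.

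The proof starts from an extension theorem (Proposition \ref{ext}). It combines the lifting theorem of \cite{BMP23} with the iteration in the $L^{2/m}$ extension theorem of Berndtsson and P\u aun \cite{BP10}. As in \cite{EP23}, a fixed ample twist replaces a global splitting. We apply it to two filtrations. The first is a flat limit of orders of vanishing, as in the study of normalized volumes \cite{BL21}, and it produces a Zariski decomposition. The second interpolates between two valuations, as in \cite{XZ21}, and it shows that the positive part is semiample. This settles the klt case and constructs the MMP, in the manner of \cite{CL13}. Horizontal lc centers are then handled by special termination and induction on the dimension.

\section{Preliminaries}

We use the terminology of \cite{Kol13,BMP23}. Positivity is relative to $V$, and pullbacks are usually omitted from the notation. A \emph{divisorial valuation} is a positive multiple of $\ord_E$ for a prime divisor $E$ on a normal birational model. Its log discrepancy on $Y$ is $a_Y(v)$. For a section $s$ of a line bundle, $v(s)$ is computed in a local trivialization, and for a set of sections we take the minimum. For a $\Q$-Cartier divisor $D$, set
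$$\sigma_v(D)=\inf\{v(D')\mid 0\le D'\sim_\Q D\}.$$

\emph{Until the end of Section \ref{s:sa}, $V$ is a complete DVR with uniformizer $\pi$ and uncountable algebraically closed residue field $\kappa$.}

Let $Y$ be normal, integral and projective over $V$, and let $G$ be a $\Q$-Cartier $\Q$-divisor. Let $B(Y,G)\subseteq H^0(Y,K_Y+\lceil G\rceil)$ be the intersection of the trace images of $H^0(Y',K_{Y'}+\lceil G_{Y'}\rceil)$ over all finite normal covers $Y'\to Y$. In the notation of \cite{BMP23}, $B^0(Y,\Theta;N)=B(Y,N-K_Y-\Theta)$. Clearly $B(Y,G)$ increases with $G$, and $B(Y,G-\dv h)=hB(Y,G)$.

\begin{thm}[{\cite[Section 4 and Theorem 7.2]{BMP23}}]\label{lift}
\begin{enumerate}
\item Finite covers may be replaced by alterations in the definition. Thus $B(Y,G)$ is unchanged by birational pullback.
\item Let $G$ be big and semiample, and let $D\not\subseteq\Supp G$ be a prime divisor with normalization $D^\nu$. Every element of $B(D^\nu,G|_{D^\nu})$ is the residue of an element of $H^0(Y,K_Y+D+\lceil G\rceil)$. If $D$ is Cartier, this element can be chosen in $B(Y,G+aD)$ for any rational $a>0$.
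\end{enumerate}
\end{thm}

To put (2) in the form of the cited theorem, choose a Cartier divisor $N$ such that $\Theta=N-K_Y-D-G$ is effective and does not contain $D$. The theorem says that $B^0_D(Y,D+\Theta;N)$ surjects onto $B(D^\nu,G|_{D^\nu})$, and by definition this module lies in the two modules in (2).

We call $\Theta\ge0$ \emph{mild} at a regular closed point $y$ if $\Theta=\Theta'+\Gamma$ near $y$, where for some $0<\epsilon\le1$ the divisor $\Theta'$ is snc with coefficients in $[0,1-\epsilon]$, $\Gamma\ge0$, and $\mult_y\Gamma<\epsilon$. The next lemma is a variant of the Seshadri criterion of \cite[Section 7]{BMP23}.

\begin{lem}\label{gen}
Let $Y$ be regular of dimension $n$, projective and flat over $V$, and let $H_0$ be very ample. Suppose that $\Theta$ is mild at $y$, $N$ is Cartier, and $N-K_Y-\Theta-(n+1)H_0$ is nef. Then some section in $B^0(Y,\Theta;N)$ is nonzero at $y$. Every such section has order greater than $\mult_x\Theta-n$ at every closed point $x$.
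\end{lem}

\begin{proof}
Blow up $y$, with exceptional divisor $E=\PP_\kappa^{n-1}$, and let $a=n-\mult_y\Theta\in(0,n]$. Then $N-K_Y-\Theta-aE$ is ample. The strict transform of $\Theta$ cuts out on $E$ a divisor $\Theta_E=\sum d_i\dv x_i+c\dv g$ with $d_i\le1-\epsilon$ and $c\deg g<\epsilon$. All exponents of the leading monomial of $g^c\prod x_i^{d_i}$ are less than $1$. Hence the cone over $(E,\Theta_E)$ is strongly $F$-regular, and $(E,\Theta_E)$ is globally $F$-regular. So $1\in B^0(E,\Theta_E;\cO_E)$ by \cite[Section 6]{BMP23}, and Theorem \ref{lift}(2) lifts this section. The last assertion follows from Theorem \ref{lift}(1) by blowing up $x$.
\end{proof}

\begin{lem}\label{sub}
Let $X$ be regular, projective and flat over $V$. If $A$ is sufficiently ample, then $v(|A+D|)\le\sigma_v(D)$ for all Cartier divisors $D$ and all divisorial valuations $v$.
\end{lem}

\begin{proof}
The test ideals of \cite{BMP24} have the following properties: $\tau(\Gamma)=\cO_X(-\Gamma)$ for integral $\Gamma$; $\tau(\Gamma+\Gamma')\subseteq\tau(\Gamma)\tau(\Gamma')$; and, for a fixed $A$, the sheaf $\tau(\Gamma)\otimes\cO_X(A+D)$ is globally generated whenever $0\le\Gamma\sim_\Q D$. The first two give $v(\tau(\Gamma))\le v(\Gamma)$, and the third concludes the proof.
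\end{proof}

We say that a $\Q$-Cartier divisor $L$ on $X$ is \emph{generically good} if there are a normal projective variety $X^{\min}$ birational to $X_{\bar K}$ and a semiample $\Q$-divisor $L^{\min}$ on it such that, on a common resolution, $L-L^{\min}$ is effective and exceptional over $X^{\min}$. A good minimal model of the geometric generic fiber gives such data.

\begin{setting}\label{set}
The pair $(X,\Delta)$ is lc and log smooth of dimension $n$, projective and flat over $V$, with $H^0(X,\cO_X)=V$. The divisor $S=\lfloor\Delta\rfloor$ has no vertical component. The $\Q$-divisor $A_0$ is semiample, and $L=K_X+\Delta+A_0$ is generically good.

We choose $r$ and an effective Cartier divisor $\Lambda\sim rL$ such that $R(X_K,\Lambda)$ is generated in degree one. For a Cartier divisor $M$, put
$$\cM(M)=\bigoplus_{j\ge0}H^0(X,M+j\Lambda)z^j\subseteq K(X)[z],\qquad R=\cM(0),\qquad Z=\Proj R_K.$$
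\end{setting}

\begin{lem}\label{lip}
In Setting \ref{set}, the following hold.
\begin{enumerate}
\item For every $M$ there are $e_1,\dots,e_l\in K(X)$ and $j_0$ such that $H^0(M+j\Lambda)\subseteq\sum e_iH^0((j+j_0)\Lambda)$ for all $j\ge0$.
\item For every ample $A$ there is a divisor $G\ge0$ such that $\mu\sigma_v(L)\le\sigma_v(A+\mu L)+v(G)$ for all rational $\mu\ge0$ and all $v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Pushing sections forward to $X^{\min}$ shows that $\cM(M)_K$ is a finite $R_K$-module. So the spaces $H^0(M+j\Lambda)$ span a finite-dimensional $K(Z)$-subspace $\mathcal E\subseteq K(X)$. Choose a basis $e_i$ whose coordinate functions $\phi_i$ send $H^0(X_K,M+j\Lambda)$ into $H^0(X_K,(j+j_0)\Lambda)$.

Let $E$ be a component of $X_\kappa$, and let $w$ be the restriction of $\ord_E$ to $K(Z)$. Since $K(Z)$ is algebraically closed in $K(X)$, the ring $\cO_{X,E}\otimes_{\cO_w}\widehat\cO_w$ is a Noetherian domain. It therefore injects into its completion $\widehat\cO_{X,E}$. Thus $\ord_E$ defines a norm on $\mathcal E\otimes\widehat{K(Z)}$. Norms on this finite-dimensional space are equivalent, so $\ord_E\phi_i(s)\ge\ord_Es-C$ for a constant $C$ and all $s\in\mathcal E$. Dividing the $e_i$ by a power of $\pi$ gives (1).

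(2) By Lemma \ref{sub} and (1), there are $M$ and $G$ with
$$\sigma_v(A+j\Lambda)\ge v(|M+j\Lambda|)\ge j\sigma_v(\Lambda)-v(G).$$
For general $\mu$, round $\mu/r$ up and replace $G$ by $G+\Lambda$.
\end{proof}

The following condition controls the horizontal lc centers. It is trivial if $S=0$.
\begin{itemize}
\item[$(*)$] For every ample $A$ there is an integer $C\ge1$ such that each divisorial valuation $v$ satisfies either $v(S)\le C\sigma_v(L)$, or $\sigma_v(A+\mu L)\ge(\mu-C)\sigma_v(L)$ for all rational $\mu\ge0$.
\end{itemize}

\section{Extension of sections}

In this section we prove the extension theorem, working in Setting \ref{set}. Let $\hat X\to X$ be the $\PP^1$-bundle with disjoint sections $X_0,X_\infty$ such that $\dv z=X_0-X_\infty+\Lambda$. Then $K_{\hat X}=K_X-X_0-X_\infty$ and $\cM(M)=H^0(\hat X\setminus X_\infty,M)$. Let $\cX=\hat X\times\PP^1$, with coordinate $T$. A \emph{lift} of $s\in\cM(M)$ is an element $\tilde s\in\cM(M)[T^{\pm1}]$ with $\tilde s|_{T=1}=s$.

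For a divisor $\Theta$ on $X$ put $\hat\Theta=\Theta+(1-\frac1{2r})(X_0+X_\infty)$. Fix $G_0\ge0$ on $X$, and an ample $H$ with $H+S$ ample. Choose a Cartier divisor $N=M+cX_\infty$ on $\hat X$ such that $N-H$ is ample and the nefness assumption of Lemma \ref{gen} holds for $\hat\Theta$ whenever $0\le\Theta\le G_0$.

\begin{prop}\label{ext}
Let $0\le\Theta\le G_0$ with $\hat\Theta$ mild at every closed point, so that $W=B^0(\hat X,\hat\Theta;N)$ is base point free. Let $M',M''$ be Cartier divisors on $X$, let $0\ne f\in H^0(M'+j\Lambda)$, and let $\fu$ be a nonempty finite set of nonzero sections of $M''+m\Lambda$. Let $0<t\le1$ and $\theta>0$ be rational with $tj\ge\theta m$, and put
$$Q=t(M'+j\Lambda)-\theta(M''+m\Lambda)-K_X+tH.$$
Assume that for all divisorial valuations $v$ of $K(X)$ and both signs,
\begin{equation}\label{hyp}
\sigma_v(Q\pm L/2)+\theta v(\fu)\le t\,v(f)+v(\Theta).
\end{equation}
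Choose lifts $\tilde\fu$ of the elements of $\fu z^m$, and finitely many divisorial valuations $v$ of $K(\cX)$, none proportional to $\ord_{T=1}$. Then for each $w\in W$, the element $wfz^j\in\cM(M+M')$ has a lift $\tilde s$ such that for these valuations
\begin{equation}\label{gain}
t\,v(\tilde s)\ge\theta v(\tilde\fu)-a_\cX(v)-tj\,v(X_\infty).
\end{equation}
Here $\tilde s$ and $\tilde\fu$ are viewed as rational sections of $N+M'$ and $M''$.
\end{prop}

\begin{proof}
Let $A$ be as in Lemma \ref{sub}, and let $q$ be so large and divisible that $t(N-H)-A/q$ is ample. On a high birational model, let $qF_\pm$ be the fixed divisor of $|A+q(Q\pm L/2)|$. Put
$$F=\min(F_++X_0/r,\ F_-+X_\infty/r).$$
Since $L\sim_\Q(X_\infty-X_0)/r$, the divisor
$$Q'=Q+A/q+(X_0+X_\infty)/2r-F$$
is semiample on a high model of $\hat X$. Since $X_0\cap X_\infty=\emptyset$, Lemma \ref{sub} and \eqref{hyp} give
\begin{equation}\label{Fb}
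0\le F\le\max(F_+,F_-)\le t\dv f-\theta\dv\fu+\Theta.
\end{equation}
In this proof, $\dv$ of a set of sections means the minimum of their divisors on a model where that minimum generates the corresponding fractional ideal.

Let $\mathfrak s$ be a set of lifts of $w_ifz^j$, where $w_i$ runs through a basis of $W$. We will improve these lifts. Take a normal model $\mathcal Y\to\cX$ on which $F$, $\dv\mathfrak s$ and $\dv\tilde\fu$ are defined and the given valuations are divisors. Write $D=\{T=1\}$, $D_\infty=\{T=\infty\}$ and $K_\cX=K_{\hat X}-D-D_\infty$. Set
\begin{align*}
\Xi&=(1-t)\dv\mathfrak s+\theta\dv\tilde\fu+F+(tj-\theta m)(X_0-X_\infty)+(1-\tfrac1{2r})(X_0+X_\infty),\\
G&=N+M'-K_{\hat X}+D_\infty-\Xi.
\end{align*}
Then $G$ is big and semiample, because
$$G\sim_\Q(1-t)(N+M'-\dv\mathfrak s)+\theta(M''-\dv\tilde\fu)+Q'+\big(t(N-H)-A/q+D_\infty\big).$$
Let $D^\nu$ be the normalized strict transform of $D$. It is birational to $\hat X$. Since $W$ is free, $\dv\mathfrak s$ restricts on $D^\nu$ to $\dv f+j(X_0-X_\infty)$. By \eqref{Fb},
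$$\Xi|_{D^\nu}\le\dv f+j(X_0-X_\infty)+\hat\Theta.$$
Hence $Wfz^j\subseteq B(D^\nu,G|_{D^\nu})$. Theorem \ref{lift}(2) extends the $w_ifz^j$ to a set $\mathfrak s'$ of rational sections of $N+M'$ which are regular at the generic point of $D$ and satisfy
$$v(\mathfrak s')>v(\Xi)-a_\cX(v)$$
at every other prime divisor of $\mathcal Y$. On $(\hat X\setminus X_\infty)\times\Gm$ we have $\Xi\ge0$, so these sections are regular there and are again lifts. Moreover
$$v(\mathfrak s')>(1-t)v(\mathfrak s)+c_v,$$
where $c_v$ is the right side of \eqref{gain}. Start with the constant lifts and iterate. Then $\liminf v(\mathfrak s)\ge c_v/t$. As the finitely many valuations are discrete, \eqref{gain} holds after finitely many steps.
\end{proof}

\section{Zariski decompositions over DVRs}

In this section we show that, under $(*)$, the positive part of $L$ is a $\Q$-Cartier divisor on a model of $Z$. We write $\bar V$ for the integral closure of $V$ in $\bar K$.

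\begin{defn}
Let $\Sigma$ be a smooth affine $K$-variety, $x\in\Sigma(\bar K)$, and $E\subseteq\cO(\Sigma)$ a $V$-submodule. Let $F^k_x(E)$ be the set of values at $T=1$ of those elements of $E[T]$ which vanish to order $k$ at $(x,1+\tau)\in\Sigma\times\mathbb A^1$. Here $\tau$ is a uniformizer of some finite extension $K'$ of $K$ over which $x$ is defined.
\end{defn}

Put $\eta=T-1$. If $\tau'$ is a uniformizer of a finite extension of $K'$, then $\tau\in\tau'V[\tau']$. Substituting for $\eta$ shows that the set obtained from a fixed $\tau$ grows with $K'$. So $F^k_x(E)$ is a submodule.

\begin{lem}\label{count}
Let $\dim\Sigma=d-1$, and let $\cS\subseteq\cO(\Sigma)$ be a $V$-subalgebra separating tangent vectors. Let $\cO\supseteq\cS$ be a complete regular local ring with residue field $\kappa$ and parameters $\tau,x_1,\dots,x_{d-1}$, such that $V'=\cO/(x_1,\dots,x_{d-1})$ is finite and flat over $V$. Suppose that the inclusion comes from a map $\Spec\cO_K\to\Sigma$ which is formally \'etale at the point $\Spec V'_K$, and let $x$ be the resulting point of $\Sigma$. If $g\in F^k_x(\cS)$, then
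$$k\le4^d\,d!\,\ord_\tau g(x).$$
\end{lem}

\begin{proof}
Let $\cJ$ be the image of $\cS[T]$ in the finite flat $V$-algebra
$$\cJ'=\cO[T]/(\eta-\tau,x_1,\dots,x_{d-1})^k.$$
Then $\cJ_K=\cJ'_K$ is the ring of jets at $(x,1+\tau)$. The graded pieces of $\cJ$ for the order of vanishing are free $V'$-modules of total rank $\ell=\binom{k+d-1}{d}$. Thus $\cJ/\eta\cJ$ has length $\ell$. The kernel of the surjection $\cS\to\cJ/\eta\cJ$ is the part of $F_x^k(\cS)$ obtained from $\tau$. For a larger field, the image of $\cS[T]$ in the jets is still finite over $V$, so the same computation gives the same colength. Therefore $F_x^k(\cS)$ equals this kernel.

We may assume that $e=\ord_\tau g(x)$ is finite. It is positive. Let $c$ be a large multiple of $e$, and let $w$ be the monomial valuation with $w(\tau)=1/c$ and $w(x_i)=1$. Put $\mathfrak a_s=\{u\in\cS\mid w(u)\ge s\}$ and $h(s)=\operatorname{length}\cS/\mathfrak a_s$. The image of $\mathfrak a_{2k}$ lies in $\eta^{ck-k}\cJ'$, which is contained in $\eta\cJ$ for $c\gg0$. So $g\cS+\mathfrak a_s\subseteq F^k_x(\cS)$ for $s\ge2k$. As $w(g)\le e/c$,
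$$\ell\le\operatorname{length}\cS/(g\cS+\mathfrak a_s)=h(s)-h(s-w(g))\le h(s)-h(s-e/c).$$
Summing in steps of $e/c$ from $2k$ to $4k$ gives $2kc\ell/e\le h(4k)\le c(4k)^d$. Since $\ell\ge k^d/d!$, the lemma follows.
\end{proof}

\begin{lem}\label{grade}
Let $\Sigma=\Sigma_0\times\Gm$ be a smooth affine $K$-variety of dimension $n$, with coordinate $z$ on $\Gm$. Fix $k$, put $\ell=\binom{k+n}{n+1}$, and let $E=\bigoplus_{m=0}^\ell E_mz^m$, where the $E_m\subseteq\cO(\Sigma_0)$ are finite $V$-modules. There are finitely many $c_i\in K(\Sigma_0)^*$ and integers $n_i>0$ with the following property. If the $c_i$ are regular and nonzero at $x\in\Sigma(\bar K)$, and no $(c_iz^{n_i})(x)$ is a unit of $\bar V$, then $E_mz^m\subseteq F^k_x(E)$ for some $m$.
\end{lem}

\begin{proof}
Let $\bar F$ be an algebraic closure of $K(\Sigma)$. The space $\Omega$ of valuations $\nu$ of $\bar F$ with $\cO_\nu\supseteq V$ and $\nu(\pi)>0$ is compact in the constructible topology. A point $x$ extends to a place $\xi:\bar F\to\bar K\cup\{\infty\}$, and $\xi^{-1}(\bar V)$ defines $\nu_\xi\in\Omega$. The sets $\{\nu(cz^j)=0\}$ are open. It therefore suffices to fix $\nu$ with
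$$\nu(z)\notin\Q\cdot\nu(K(\Sigma_0)^*)$$
and to prove the conclusion whenever $\nu_\xi$ is near $\nu$.

\medskip
\textbf{Step 1.} We construct charts at $\nu$. By \cite{dJ96}, $\cO_\nu$ is a filtered union of regular local rings $\cO$ which it dominates, which are essentially of finite type over $V$, and whose fraction fields contain $K(\Sigma)$. Choose parameters $t_1,\dots,t_a$ of $\cO$ and lifts $t_{a+1},\dots,t_{n+1}$ of a separating transcendence basis of its residue field.

Let $\cA$ be the strict henselization of $V[Y_1,\dots,Y_{n+1}]$ at $(\pi,Y_1,\dots,Y_a)$, and let $J=(Y_1,\dots,Y_a)$. The map $Y_i\mapsto t_i$ is unramified, so it gives a surjection $\cA\to\cO^{\rm sh}\subseteq\cO_\nu$. Its kernel is principal. Since $\cO^{\rm sh}/J$ is a field, it has a generator $\Pi\equiv\pi\bmod J$.

If $\cO\subseteq\cO'$, lift the $t_i$ to $\cA'$, taking the lifts in $J'$ for $i\le a$. This defines $\cA\to\cA'$, compatible with the maps to $\cO_\nu$ and sending $J$ into $J'$. Reduction modulo $J'$ shows that $\Pi$ maps to a unit times $\Pi'$. Hence base change along $\cA_{(\Pi)}\to\cA'_{(\Pi')}$ preserves lengths.

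\medskip
\textbf{Step 2.} Let $\mathfrak p$ be the point of $\Sigma\times_K\Spec\cA_{(\Pi)}$ given by $K(\Sigma)\subseteq\Frac(\cA/\Pi)$. Its local ring is regular of dimension $n+1$, so the quotient by $\mathfrak p^k$ has length $\ell$ over $\cA_{(\Pi)}$. We claim that, on some chart, there is an endomorphism $\Phi$ of $E\otimes\cA$ whose image vanishes to order $k$ at $\mathfrak p$ and whose determinant divides $\Pi^\ell$.

Start with a basis $u_1,u_2,\dots$ of $E$. Let $\mathcal N$ be the $\cA_{(\Pi)}$-span of the $u_i$ modulo $\mathfrak p^k$. If $\mathcal N\ne0$, choose a surjection $\mathcal N\to\Frac(\cA/\Pi)$. Let $\alpha_i$ be the image of $u_i$, numbered so that $\nu(\alpha_1)$ is minimal. After enlarging the chart, $\alpha_i/\alpha_1$ lifts to some $b_i\in\cA$. Replace $u_1$ by $\Pi u_1$, and $u_i$ by $u_i-b_iu_1$ for $i>1$. This multiplies the determinant by $\Pi$ and decreases the length of $\mathcal N$. The claim follows after at most $\ell$ steps.

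\medskip
\textbf{Step 3.} These data descend to an \'etale $V[Y]$-algebra $\cA_0$. If $\nu_\xi$ is near $\nu$, then $\xi$ maps $\cA_0$ into a finite extension $V[\tau]$ of $V$, with uniformizer $\tau$, and maps $Y_1,\dots,Y_a$ to non-units. Fix a set-theoretic section $\kappa\to V$ sending $0$ to $0$. By \'etaleness, $\xi$ lifts along $\eta\mapsto\tau$ to a map $\psi:\cA_0\to V[[\eta]]$ such that the constant terms of the $\psi(Y_i)$ lie in the image of this section. The constant term $\psi_0:\cA_0\to V$ sends $\Pi$ to $\pi$, and it depends only on the reduction $\cA_0\to\kappa$ of $\xi$.

The point $(x,\xi)$ lies in the closure of $\mathfrak p$ in the smooth scheme $\Sigma\times\Spec\cA_{0,K}$. So the image of $\Phi$ vanishes there to order $k$. Applying $\psi$ and truncating power series, we find that $F^k_x(E)$ contains the image $E'$ of $\psi_0(\Phi)$. It has colength at most $\ell$ in $E$.

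\medskip
\textbf{Step 4.} Choose $\gamma\in V^\times$ such that $1,\gamma,\dots,\gamma^\ell$ have distinct residues. By the assumption on $\nu(z)$, the residue field of $\nu$ is that of its restriction to $\overline{K(\Sigma_0)}$, and $z\mapsto\gamma z$ preserves $\nu$ on $\overline{K(\Sigma_0)}(z)$. So this automorphism extends to one of $\bar F$ which fixes $\nu$ and acts trivially on its residue field.

If $\nu_\xi$ is near $\nu$, Step 3 thus applies to all the places $\xi\circ\gamma^i$ with $0\le i\le\ell$, and they have the same reduction on $\cA_0$. Therefore $E'\subseteq F^k_{\gamma^ix}(E)$ for these $i$. By the Vandermonde determinant, $F^k_x(E)$ contains all homogeneous components of elements of $E'$. They span a graded submodule of colength at most $\ell$, which must contain one of the $\ell+1$ graded pieces of $E$.
\end{proof}

We return to Setting \ref{set} and put
$$p_v=v(\Lambda)-\sigma_v(\Lambda)=\sup\{-v(h)/j\mid j\ge1,\ 0\ne h\in H^0(j\Lambda)\},$$
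where $h$ is viewed as a rational function. Thus $0\le p_v\le v(\Lambda)$, and $p_v$ depends only on $v|_{K(Z)}$.

\begin{lem}\label{select}
Let $Y$ be a normal projective model over $V$ of $K(X)$ or of $K(Z)$. Let $D_1,\dots,D_l$ be $\Q$-Cartier divisors which are totally ordered near each point of $Y$. Suppose that $p_v\in\{v(D_1),\dots,v(D_l)\}$ for every divisorial valuation $v$ of $K(X)$ with $v(\pi)>0$. Then there is a nef $\Q$-Cartier divisor $P$ on $Y$ with $p_v=v(P)$ for all divisorial $v$.
\end{lem}

\begin{proof}
Take a regular alteration $X'\to X$ dominating $Y$, with an snc divisor containing $X'_\kappa$, $\Lambda$ and the $D_i$. At a closed point $x$, consider the monomial valuations in coordinates adapted to this divisor. As a function of the weights, $p$ is finite, convex and lower semicontinuous on the closed orthant, hence continuous. On the open orthant, two of the linear functions $v(D_i)$ are either equal or nowhere equal. So $p$ coincides with one of them. Hence $P'=\sum_Ep_{\ord_E}E$ is locally on $X'$ equal to one of the $D_i$.

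If $D_i=D_j$ near $x$, then this holds near the image of $x$ in $Y$, since the two are comparable there. So $P'$ descends to a $\Q$-Cartier divisor on the Stein factorization of $X'\to Y$. Since $p_v$ depends only on $v|_{K(Z)}$, this divisor is the pullback of $P=\sum_{E\subset Y}p_{\ord_E}E$. Taking norms, $P$ is $\Q$-Cartier. We may choose $X'$ to contain a divisor over any given $v$, so $p_v=v(P)$.

In particular, $P'$ has effective representatives of arbitrarily small multiplicity at any closed point. By Lemma \ref{gen}, there is $H'$ such that $H'+jP'$ is free for all divisible $j$. So $P$ is nef.
\end{proof}

\begin{thm}\label{zar}
In Setting \ref{set}, assume $(*)$. Then there are a normal projective model $Y$ of $Z$, obtained from the image of $|\Lambda|$ by blowing up vertical ideals and normalizing, and a nef $\Q$-Cartier divisor $P$ on $Y$ such that $p_v=v(P)$ for all divisorial $v$.
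\end{thm}

\begin{proof}
\textbf{Step 1.} We first check \eqref{hyp}. Choose an effective very ample $A$ as in Lemma \ref{sub} with $A+S$ ample. Take $G$ from Lemma \ref{lip}(2) and $C$ from $(*)$. Fix a rational $0<\theta\le1/4C$ so small that $\hat\Theta$ is mild everywhere for
$$\Theta=\Delta-S/4C+\theta G.$$
Take $G_0=\Theta$. Put $d=n+2$, and choose integers
$$k>(3\cdot4^dd!+n+2)/\theta,\qquad\ell=\tbinom{k+n}{n+1},\qquad C_0\ge\ell+2/\theta.$$
We claim that \eqref{hyp} holds if $f\in H^0(bA+j\Lambda)$, $j\ge C_0b>0$, $t=1/b$, and $\fu$ is a basis of $H^0(A+m\Lambda)$ with $m\le\ell$.

Put $\mu=rj/b$. For any rational $\rho\in[\theta,1]$,
$$Q\pm L/2\sim_\Q(1-\rho)(A+\mu L)+(\rho\mu-\theta mr-1\pm\tfrac12)L+(\rho-\theta)A+\Delta+A_0+tH,$$
and the coefficient in the second term is non-negative. We have $v(\fu)\le mr\sigma_v(L)$ and $\sigma_v(A+\mu L)\le t\,v(f)$. So the left side of \eqref{hyp} is at most
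$$t\,v(f)+v(\Delta)+\rho\big(\mu\sigma_v(L)-\sigma_v(A+\mu L)\big)-\tfrac12\sigma_v(L)-(\rho-\theta)v(S).$$
In the first case of $(*)$, take $\rho=\theta$ and use Lemma \ref{lip}(2). In the second case take $\rho=1/2C$. Both give the claim.

\medskip
\textbf{Step 2.} Apply Lemma \ref{grade} to $\Sigma_0=X_K\setminus\Supp(A+\Lambda)$ and $E_m=H^0(A+m\Lambda)$. We show that
\begin{equation}\label{list}
p_v\in\{-v(c_i)/n_i\}_i
\end{equation}
for every $v=\ord_D$, where $D$ is a vertical prime divisor on a normal model $X^*\to X$.

Let $\lambda=\alpha/\beta\ge p_v$, with $\alpha,\beta$ integers, $\beta>0$ and $C_0\beta(\lambda-p_v)\le1$. It suffices to prove that $\lambda$ lies in the finite set in \eqref{list}. Indeed, if $p_v$ is rational we take $\lambda=p_v$, and if it were irrational there would be infinitely many such $\lambda$.

Let $\cS=\bigoplus_{b\ge0}\cM(bA)y^b\subseteq\cO(\Sigma_0\times\Gm^2)$. Give a monomial $hy^bz^j$ the weight $\beta v(h)+eb+\alpha j$, where $h$ is viewed as a rational function. Let $e$ be the least integer for which all monomials of $\cS$ have non-negative weight. It exists by Lemma \ref{lip}(2). Some monomial with $b>0$ has weight less than $b$. Multiply a power of it by a suitable element of $R$. By the choice of $\lambda$, we obtain a monomial $fy^bz^j$ with $j\ge C_0b>0$ and weight at most $3b$.

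Let $q\in D$ be a general closed point, with parameters $x_0,\dots,x_{n-1}$ such that $D=\{x_0=0\}$. Put
$$\cO=\widehat\cO_{X^*,q}[\tau][[\zeta_1,\zeta_2]]/(\tau^\beta-x_0),\qquad y=\tau^e(1+\zeta_1),\qquad z=\tau^\alpha(1+\zeta_2).$$
Then $\cS\subseteq\cO$, and we are in the situation of Lemma \ref{count}. At the resulting point $x$, the function $fy^bz^j$ has $\tau$-adic order at most $3b$.

Suppose that $\lambda$ is not in the set in \eqref{list}. Apply Lemma \ref{grade} to the image of $x$ in $\Sigma_0\times\Gm$. For some $m\le\ell$, a basis of $E_mz^m$ has lifts vanishing to order $k$ at one closed point $(x,1+\tau')$ of $\cX_K$. The order at this point has log discrepancy $n+1$. Apply Proposition \ref{ext} to this valuation and to $f^i$, with $w\in W$ nonzero at $x$. Multiply by a section $c$ of $b_0A-M$ which is nonzero at $x$, for a fixed $b_0$. We get
$$cwy^{b_0}(fy^bz^j)^i\in F_x^{\lceil ib(\theta k-n-1)\rceil}(\cS).$$
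Lemma \ref{count} gives $ib(\theta k-n-1)\le4^dd!\,(3ib+O(1))$. For $i\gg0$ this contradicts the choice of $k$, and \eqref{list} follows.

\medskip
\textbf{Step 3.} Choose $X^*$ on which the divisors $-\dv(c_i)/n_i$ are locally totally ordered and the mobile part $P_0$ of $|\Lambda|$ is free. Lemma \ref{select} gives a nef $P$ on $X^*$, and $P-P_0$ is vertical. It remains to descend $P$.

The morphism $g:X^*_K\to Z$ has geometrically connected fibers. On the normalized closure of a curve in a geometric fiber of $g$, the vertical divisor $P-P_0$ is nef, hence a multiple of the special fiber. So the order of $P-P_0$ along a $\bar V$-point depends only on its image in $Z(\bar K)$. Consequently the two pullbacks of $P-P_0$ agree on the normalized closure of each component of $X_K^*\times_ZX^*_K$.

Let $\nu$ be any valuation of $K(X)$ with $\cO_\nu\supseteq V$ and $\nu(\pi)>0$. Let $\zeta\in Z$ be the center of $\cO_\nu[1/\pi]$. The value $\nu(P-P_0)$ can be computed on the residue field of $\cO_\nu[1/\pi]$, with its induced valuation. By the previous paragraph, we may replace the corresponding point of $g^{-1}(\zeta)$ by one which is algebraic over the residue field of $\zeta$. Hence $j\nu(P-P_0)=\nu(s_1/s_2)$ for some $j>0$ and sections $s_1,s_2$ of some $\cO(i)$ on the image of $|\Lambda|$, both nonzero at $\zeta$. For $a\gg0$ this reads
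$$j\nu(P-P_0)=\nu(s_1,\pi^a)-\nu(s_2,\pi^a),$$
where $(s_1,\pi^a)$ and $(s_2,\pi^a)$ are vertical ideal sheaves. This equality is an open condition on $\nu$ in the constructible topology. By compactness, finitely many such equalities suffice. Blow up the ideals which occur, and then further vertical ideals to make the resulting divisors locally totally ordered. Lemma \ref{select} applies to the normalization $Y$.
\end{proof}

\section{Semiampleness over DVRs}\label{s:sa}

In this section we prove that $P$ is semiample. For a line bundle $P$ on a scheme $W$, write $\tilde W=\Spec_W\bigoplus_{j\in\mathbb Z}P^j$. If $W$ is projective over $\kappa$, a \emph{chain class} is an equivalence class for the relation on $\tilde W(\kappa)$ generated by lying on a complete irreducible curve in $\tilde W$.

\begin{prop}\label{crit}
Let $P$ be a nef line bundle on a projective $\kappa$-scheme $W$. Suppose that
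\begin{enumerate}
\item[(a)] every chain class lies in a complete closed subset of $\tilde W$;
\item[(b)] if $W'\subseteq W$ is a subvariety with $P|_{W'}$ not big, then a general point of $\tilde W'$ lies on a complete curve in $\tilde W'$.
\end{enumerate}
Then $P$ is semiample.
\end{prop}

\begin{proof}
Both conditions pass to multiples of $P$ and to pullbacks by projective morphisms. They also descend along surjections with connected fibers: chains lift, and for (b) we use a generically finite multisection. We argue by induction on $\dim W$, and we may assume that $W$ is reduced.

\medskip
\textbf{Step 1.} Suppose that $W$ is normal and irreducible. By Keel's theorem \cite[Theorem 1.9]{Kee99}, $P$ is semiample if it is so on the union of the subvarieties where it is not big. This settles the big case by induction.

Otherwise, by (b) and the uncountability of $\kappa$, some family of complete curves dominates $\tilde W$. Cut down its base, flatten a compactification, and alter the base. We obtain a surjection $\mathcal C\to W$ from a normal projective variety, and an equidimensional morphism $\mathcal C\to B$ with connected fibers, such that $B$ is smooth of dimension $\dim W-1$ and $P$ is trivial on the generic fiber. Then $P|_{\mathcal C}$ is represented by a nef vertical divisor. By Zariski's lemma over the codimension one points of $B$, a multiple of it is pulled back from $B$. By induction $P|_{\mathcal C}$ is semiample. Since $W$ is normal, so is $P$.

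\medskip
\textbf{Step 2.} In general we may now assume that $P$ is free on the normalization $W^\nu$. Let $\mathcal Q=\Spec(\kappa\oplus\bigoplus_{j>0}H^0(W^\nu,jP))$, and let $\mathcal Q^\circ$ be the complement of the vertex. The map $\tilde W^\nu\to\mathcal Q^\circ$ is proper with connected fibers. Let $\mathcal R_1\subseteq\mathcal Q^\circ\times\mathcal Q^\circ$ be the image of $\tilde W^\nu\times_{\tilde W}\tilde W^\nu$, and let $\mathcal R_i$ be its $i$-fold composite. These sets are closed, $\Gm$-invariant and proper over both factors.

Complete subsets of $\mathcal Q^\circ$ are finite. So by (a) each class of $\bigcup\mathcal R_i$ is finite. The constructible sets over which $\mathcal R_i=\mathcal R_{i+1}$ increase and cover $\mathcal Q^\circ(\kappa)$. By uncountability, one of them is everything. Adding the vertex to $\mathcal R_i$ gives a set-theoretic equivalence relation on $\mathcal Q$, which is finite by the graded Nakayama lemma.

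In characteristic $p$ such a relation has a geometric quotient \cite[Theorem 6]{Kol12}. Thus $\cO(\mathcal Q)$ is finite over its graded subring of invariants, and the homogeneous invariants of positive degree have no common zero on $W^\nu$. The two pullbacks of an invariant section to $(W^\nu\times_WW^\nu)_{\rm red}$ agree. So a $p$-power of it descends to $W$, by descent for perfect schemes \cite[Theorem 4.1]{BS17}.
\end{proof}

\begin{thm}\label{local}
In Setting \ref{set}, assume $(*)$. Then $R$ is finitely generated.
\end{thm}

\begin{proof}
Take $Y$ and $P$ from Theorem \ref{zar}. After replacing $\Lambda$ by a multiple, $P$ is Cartier and $H_Y=P-E$ is ample for a vertical Cartier divisor $E\ge0$. By Fujita vanishing \cite{Kel03}, we may also assume that $H_Y+jP$ is free for all $j\ge0$. We have $R=R(Y,P)$.

Let $X'\to X$ be a regular alteration dominating $Y$. It suffices to show that $P$ is semiample on $X'$. By \cite[Theorem 1.2]{Wit21} this may be checked on $X'_K$ and $X'_\kappa$, and it is clear on $X'_K$. We will verify Proposition \ref{crit} for $X'_\kappa$.

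Let $\hat Y\supseteq\tilde Y$ and $\hat X'\supseteq\tilde X'$ be the $\PP^1$-bundles defined by $P$. Denote the two sections of $\hat Y$ by $Y_0$ and $Y_\infty$. The divisor $\hat P=Y_\infty\sim Y_0+P$ is nef.

\medskip
\textbf{Step 1.} We separate points of $\tilde Y$. Fix an integer $a$, to be chosen in Step 2. Let $J\ge1$ bound the length of $\cO_{\hat Y}/\fm_y^a$ for all closed points $y$, and put $\hat H=H_Y+J\hat P$. This divisor is ample and free. For a closed point $y\in\tilde Y_\kappa$, consider the sections of $\hat H$ lying in $\fm_y^a$. Their base locus lies in $\hat Y_\kappa$. Let $\Phi_y$ be its connected component through $y$, and let $\fq_y\subseteq\fm_y^a$ be the part of the base ideal supported on $\Phi_y$.

On a curve in the base locus, the sections of $\hat H$ span a space of dimension at most $J$. On a curve meeting both $\tilde Y$ and $Y_0\cup Y_\infty$, the spaces $H^0(H_Y+jP)z^j$ with $0\le j\le J$ give $J+1$ distinct vanishing orders. Hence $\Phi_y\subseteq\tilde Y$.

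By B\'ezout's theorem, the total degree of $\Phi_y$ is bounded independently of $y$. A connected closed subset of $\hat Y_\kappa$ through $y$ lies in $\tilde Y$ if and only if $P$ and $\hat P$ are numerically trivial on it. So by the properness of Chow varieties, there is a complete closed set $\Psi_y\subseteq\tilde Y_\kappa$ containing every $y'$ with $\Phi_y\cap\Phi_{y'}\ne\emptyset$.

Let $y'\notin\Psi_y$. Blow up $\fq_y\fq_{y'}$, with exceptional divisors $E_y$ and $E_{y'}$. Both $\hat H-E_y$ and $\hat H-E_{y'}$ are nef, so $3\hat H-E_y-E_{y'}$ is ample. By Serre vanishing, for $q\gg0$ every $u\in H^0(Y,3qH_Y)$ can be written as
\begin{equation}\label{dec}
u=u_1+u_2,\qquad u_1\in H^0(\fm_y^{aq}(3q\hat H)),\quad u_2\in H^0(\fm_{y'}^{aq}(3q\hat H)).
\end{equation}

\medskip
\textbf{Step 2.} Let $x,x'\in\tilde X'$ be closed points over $y,y'$. We claim that there are a constant $C_2$ and an ample $H'$ on $\hat X'$, independent of these points, such that for every integer $e\ge1$
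\begin{equation}\label{sep}
\text{some section of $H'+C_2e\hat P$ is nonzero at $x'$ and has order $\ge e-n-2$ at $x$.}
\end{equation}

Fix a rational $0<\epsilon\le1$ such that the vertical coefficients of $\Delta+\epsilon N_0X_\kappa$ are less than $1$, where $E\le N_0Y_\kappa$. We apply Proposition \ref{ext} with $M'=M''=0$, $f\in H^0(j\Lambda)$, $t=3/j$, $m=3q$, $\theta=\epsilon/3q$, and $\fu$ a basis of $H^0(Y,3qH_Y)$. Then
\begin{gather*}
\theta v(\fu)\le\epsilon r\sigma_v(L)+\epsilon N_0v(\pi),\\
Q\pm L/2\sim_\Q((3-\epsilon)r-1\pm\tfrac12)L+\Delta+A_0+tH.
\end{gather*}
As $H+S$ is ample, \eqref{hyp} holds for $\Theta=\Delta-tS+\epsilon N_0X_\kappa$. This is an snc divisor with coefficients less than $1$. Taking $G_0=\Delta+N_0X_\kappa$, the divisor $N$ does not depend on $j$.

Let $v_1$ and $v_2$ be the orders at $(x,0)$ and $(x',\infty)$ on $\hat X'\times\PP^1$, restricted to $K(\cX)$. A fixed rational function or form has bounded order at all closed points. So $a_\cX(v_i)$, $v_i(X_\infty)$ and $|v_i(N)|$ are bounded by a constant $C_1$ independent of $x$, $x'$ and $a$. Take $q$ even, and use \eqref{dec} to define the lifts
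$$\tilde u=(T^{-aq/2}u_1+T^{aq/2}u_2)z^{3q}.$$
Then $\theta v_i(\tilde\fu)\ge\epsilon a/6$. Choose $a$ with $\epsilon a/6\ge4C_1+6$.

Apply \eqref{gain} to $v_1$, $v_2$ and $\ord_{X_\infty}$. For $j\gg0$ we get a lift $\sum s_iT^i$ of $wfz^j$, of degree at most $C_2j$ in $z$, such that $\ord_xs_i+i\ge j$ and $\ord_{x'}s_i-i\ge j$ as rational functions. Thus $s=\sum_{i\le0}s_i$ satisfies
$$\ord_xs\ge j,\qquad\ord_{x'}(s-wfz^j)\ge j.$$
By Lemma \ref{lip}(1), $s$ is a section of $G'+C_2j\hat P$ for a fixed effective divisor $G'$ on $X'$.

Choose $w$ generating $N$ at the center of $v_2$. Since $p_v=v(P)$ for all $v$, we can choose $f$ of arbitrarily large degree $j$ with $\ord_{x'}(fz^j)\le j/2e$. Then $e/j$ times the divisor of the section $s$ has multiplicity less than $1$ at $x'$ and at least $e$ at $x$. Lemma \ref{gen} gives \eqref{sep}.

\medskip
\textbf{Step 3.} Fix $x$, and let $\Psi\subseteq\tilde X'_\kappa$ be the preimage of $\Psi_y$. It is complete, and \eqref{sep} holds for all $x'\notin\Psi$.

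Let $\Gamma\subseteq\tilde X'_\kappa$ be a complete irreducible curve through points $x_1,x_2$. Let $s$ be a nonzero section of $H'+j\hat P$. Apply Lemma \ref{gen} to $\dv s/(1+\ord_{x_1}s)$ at $x_1$, and restrict the resulting section to $\Gamma$. Since $\hat P\cdot\Gamma=0$, we obtain
$$\ord_{x_2}s\le C_\Gamma(1+\ord_{x_1}s),$$
with $C_\Gamma$ independent of $j$ and $s$. Applied along a chain, this excludes \eqref{sep} for $x'$ in the chain class of $x$. So that class lies in $\Psi$, which proves (a).

Let $W'\subseteq X'_\kappa$ be a subvariety, and suppose that $x\in\tilde W'$ lies on no complete curve in $\tilde W'$. Every curve $\Gamma$ through $x$ in the closure $\hat W'$ then contains a point of $\tilde W'\setminus\Psi$. By \eqref{sep}, $C_2\hat P\cdot\Gamma\ge\mult_x\Gamma$. So $\hat P|_{\hat W'}$ has positive Seshadri constant at $x$, and
$$P^{\dim W'}\cdot W'=\hat P^{\dim W'+1}\cdot\hat W'>0.$$
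This proves (b).
\end{proof}

\section{MMP with scaling over Dedekind schemes}

From now on $V$ is as in the introduction. Replacing $V$ by $H^0(X,\cO_X)$, we assume that $X_K$ is geometrically integral. For each closed point of $\Spec V$, choose a complete extension $V^\sharp$ of its local ring with the same uniformizer and with uncountable algebraically closed residue field. As the residue field is perfect, this base change is regular. It preserves normality and log smoothness, and it commutes with forming sections and base ideals.

\begin{cor}\label{global}
Let $(X,\Delta)$ and $L$ be as in Setting \ref{set}, but over $V$.
\begin{enumerate}
\item For every divisor $D$ and divisorial valuation $v$, we have $\liminf_{b\to0^+}\sigma_v(L+bD)\ge\sigma_v(L)$.
\item If $(*)$ holds over every $V^\sharp$, then $R(X,L)$ is finitely generated.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), extend $v$ to a suitable base change and use Lemma \ref{lip}(2). For (2), spread out $X^{\min}$ and $L^{\min}$ after a finite extension of $K$. This gives finite generation over a nonempty open subset of $\Spec V$. At the finitely many remaining points, use Theorem \ref{local} and faithful flatness.
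\end{proof}

Let $(X,\Delta)$ be a $\Q$-factorial dlt pair, projective and flat over $V$, with a log resolution, and put $L=K_X+\Delta$.

\begin{prop}\label{adj}
If $D_1,\dots,D_l$ are $\Q$-divisors with $D_i-L$ ample, then $R(X;D_1,\dots,D_l)$ is finitely generated.
\end{prop}

\begin{proof}
Replacing $\Delta$ by $(1-\epsilon)\Delta$, we may assume that the pair is klt. On a log resolution, give the exceptional divisors coefficients close to $1$, and subtract from the pullbacks of the $D_i-L$ a small relatively anti-ample exceptional divisor. This does not change the ring, so we may assume that the pair is log smooth.

Let $\PP=\PP(\bigoplus\cO(rD_i))$, with tautological class $\xi$ and toric boundary $B$. Then $\xi/r-(K_\PP+\Delta+B)=\xi/r-L$ is ample. So $\xi/r-(K_\PP+\Delta+(1-\epsilon)B)$ is ample for small $\epsilon>0$. If $\xi$ is not pseudo-effective, the ring is trivial. Otherwise $\xi$ is generically good by \cite{BCHM10}, and Corollary \ref{global}(2) applies with $S=0$.
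\end{proof}

For a birational contraction $X\dashrightarrow X_i$ and a divisor $D$ with $\Q$-Cartier transform $D_i$, write $e_i(D)=D-D_i$ on a common model. In an MMP with scaling of $A$, the \emph{scaling number} $\lambda_i$ is the least $\lambda\ge0$ with $L_i+\lambda A_i$ nef.

\begin{prop}\label{mmp}
We can run an $L$-MMP with scaling of any ample $\Q$-divisor $A$. The $\lambda_i$ are rational, and $L_i+\lambda A_i$ is semiample for every positive rational $\lambda\in[\lambda_i,\lambda_{i-1}]$. If such an MMP is infinite, then $\lambda_i\to0$.
\end{prop}

\begin{proof}
Fix a finite-dimensional rational space of divisors which contains $L$ and $A$ and spans $N^1(X/V)$. Suppose that $\phi:X\dashrightarrow X_i$ has been constructed, and let $\lambda\in[\lambda_i,\lambda_{i-1}]$ be positive. Then $L+\lambda A=\phi^*(L_i+\lambda A_i)+E$ with $E\ge0$ exceptional. A divisor $D'$ on $X_i$ has the same sections as $\phi^*D'+E'$ for every exceptional $E'\ge0$. Take $E'$ rational and close to $E$. By Proposition \ref{adj}, the multi-section ring of a small rational polytope around $L_i+\lambda A_i$ is finitely generated.

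A point is outside the stable base locus of $D'$ exactly when $D'$ lies in the convex hull of the normalized degrees of the generators which do not vanish at that point. So the semiample divisors are the rational points of a rational subpolytope. It contains the ample ones. Hence near $L_i+\lambda A_i$ the nef cone is rational polyhedral and its rational points are semiample.

If $\lambda_i>0$, it follows that $\lambda_i$ is rational and that some facet through $L_i+\lambda_iA_i$ is dual to an $L_i$-negative extremal ray. A rational interior point $D'$ of any such facet, close to $L_i+\lambda_iA_i$, defines the contraction of the ray. Nearby points of the facet define the same contraction, so $\Q$-divisors which are trivial on the ray descend. If the contraction is small, then $R(X_i;D',D'+\epsilon L_i)$ is finitely generated for small $\epsilon>0$. Localizing at sections of $D'$ shows that the flip exists. As usual, the next pair is $\Q$-factorial and dlt.

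Suppose that the MMP is infinite with $\lambda_i\ge b>0$. Add the finitely many contracted divisors to our space. Each $X_i$ is $\Proj R(X,D)$ for some $\Q$-divisor $D$ in a fixed small polytope around the segment $L+[b,\lambda_0]A$. The multi-section ring of this polytope is finitely generated, and $\Proj R(X,D)$ depends only on which of the above convex hulls contain $D$. So only finitely many maps $X\dashrightarrow X_i$ occur. This is impossible, since each step increases some discrepancy.
\end{proof}

\section{Special termination}

In this section we prove special termination along horizontal lc centers and deduce the main theorems. We use the following facts on adjunction, which reduce to excellent surfaces (see \cite[Section 2.2 and Chapters 3, 4]{Kol13} and \cite[Section 2]{Wal23}). Let $(Y,\Theta)$ be lc, and let $D$ be a component of $\lfloor\Theta\rfloor$. The different on $D^\nu$ defines an lc pair, and if the coefficients of $\Theta$ range in a DCC set, then so do those of the different. If a second component of $\lfloor\Theta\rfloor$ passes through a codimension one point of $D$, then no other component of $\Theta$ does, and the different has coefficient one there.

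The first lemma is a form of \cite[Theorem 18.22]{K92}.

\begin{lem}\label{free}
Let $(Y,\Theta)$ be an lc pair of dimension $n$, and let $\mathfrak d$ be a linear system of $\Q$-Cartier Weil divisors. If $a_{Y,\Theta}(v)\ge(n+1)v(\mathfrak d)$ for all divisorial $v$, then the members of $\mathfrak d$ have no common point.
\end{lem}

\begin{proof}
Let $H_1,\dots,H_{n+1}$ be independent universal members of $\mathfrak d$ on $Y\times\mathbb A^N$. Locally over a model resolving $\mathfrak d$, their moving parts are coordinate hyperplanes. So $(Y\times\mathbb A^N,\Theta+\sum H_j)$ is lc. If $y$ is a common point, then all $H_j$ pass through the generic point of $\{y\}\times\mathbb A^N$, which has codimension at most $n$.

However, at a point of codimension $c$ of an lc pair, the reduced boundary supports at most $c$ effective $\Q$-Cartier divisors through that point with pairwise no common component. This is clear for $c=1$. In general we restrict to the normalization of a component of one of them and use induction and the facts above.
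\end{proof}

\begin{lem}\label{term}
Let $(Y,\Theta)$ be an lc pair projective over $V$, put $L=K_Y+\Theta$, and let $A$ be $\Q$-Cartier. Suppose that $R(Y,L)$ is finitely generated and nonzero in some positive degree, and that $\liminf_{b\to0^+}\sigma_v(L+bA)\ge\sigma_v(L)$ for every $v$. Then there is $b_0>0$ with the following property. Let $Y\dashrightarrow Y_i$ be a birational contraction with $L_i$ and $A_i$ $\Q$-Cartier, and let $0<b<b_0$ be rational. If $L_i+bA_i$ is semiample, $e_i(L+bA)\ge0$ and $e_i(A)\le0$, then $L_i$ is semiample.
\end{lem}

\begin{proof}
Choose $m$ with $mL$ Cartier and $R(Y,mL)$ generated in degree one. Let $F$ be the fixed divisor on a model resolving $|mL|$, so that $\sigma_v(L)=v(F)/m$ for all $v$. Fix $\epsilon>0$ with $(\dim Y+1)m\epsilon\le1-\epsilon$. Apply the assumption to the finitely many components of $F$. For small $b$, every effective representative of $L+bA$ pulls back to a divisor $\ge(1-\epsilon)F/m$. Hence for all $v$,
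$$v(e_i(L))\ge v(e_i(L+bA))=\sigma_v(L+bA)\ge(1-\epsilon)\sigma_v(L).$$
It follows that $a_{Y_i,\Theta_i}(v)\ge(1-\epsilon)\sigma_v(L)$, while
$$v(|mL_i|)=m\big(\sigma_v(L)-v(e_i(L))\big)\le m\epsilon\,\sigma_v(L).$$
By Lemma \ref{free}, the members of $|mL_i|$ have no common point.
\end{proof}

The next proof follows the outline of \cite{Fuj07} and \cite[Section 3]{XX21}, with Lemma \ref{term} in place of an MMP on the strata.

\begin{thm}\label{special}
Assume $(\mathrm G_{n-1})$ and Theorem \ref{fg} in dimensions less than $n$. Let $(X,\Delta)$ be a log smooth lc pair of dimension $n$, projective and flat over $V$, such that $S=\lfloor\Delta\rfloor$ has no vertical component. In any $(K_X+\Delta)$-MMP with scaling of an ample $A$, all but finitely many steps are isomorphisms near $S_i$.
\end{thm}

\begin{proof}
We may assume that the MMP is infinite. Then $\lambda_i\to0$, and eventually all steps are flips. All strata of $S$ are horizontal. Call a stratum \emph{persistent} if every step is an isomorphism at its generic point. We show, by induction on the dimension of a persistent stratum $W$, that the flips are eventually disjoint from its transform.

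Let $W_i$ be the normalization of this transform. By repeated adjunction, $L_i|_{W_i}=K_{W_i}+\Theta_i$, where the coefficients of $\Theta_i$ lie in a fixed DCC set. Let $a_i(E)$ be the log discrepancy of a divisor $E$ over $(W_i,\Theta_i)$. By the negativity lemma, $a_i(E)\le a_{i+1}(E)$, with equality exactly when the step is an isomorphism at the generic point of the center of $E$. In particular, a prime divisor of $W_i$ which is not a divisor on $W$ has $a_0(E)<1$.

\medskip
\textbf{Step 1.} Let $S'$ be the sum of the components of $S$ not containing $W$. Each component of $S_i'|_{W_i}$ has coefficient one in $\Theta_i$. So it has $a_0=a_i=0$, and it is the transform of a smaller stratum. By induction, there is $i_0$ such that the later flips are disjoint from $S'_i|_{W_i}$.

Suppose that $i\ge i_0$ and that a prime divisor $E\subseteq W_{i+1}$ maps into the flipped locus. Then $a_{i_0}(E)<1$, and the center of $E$ on $W_{i_0}$ is not in $S'_{i_0}$. The first $i_0$ steps are $(L-\epsilon S')$-negative for a fixed small $\epsilon>0$. So $E$ has log discrepancy less than $1$ for the log smooth klt pair $(W,\Theta_0-\epsilon S'|_W)$. There are finitely many such $E$. Each occurs only finitely often, since $a_{i+1}(E)$ strictly increases within an ACC set.

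Thus there is $i_1$ such that, for $i\ge i_1$, the map $W_{i_1}\dashrightarrow W_i$ is a birational contraction which pushes the restrictions of $L_{i_1}$ and $A_{i_1}$ forward to those of $L_i$ and $A_i$.

\medskip
\textbf{Step 2.} The divisors of $W_{i_1}$ which are exceptional over $W$ have $a_0<1$. So they can be extracted by successively blowing up strata of $\Supp\Theta_0$ and of its total transforms. Let $W'$ be the resulting model, and give each prime divisor $E\subseteq W'$ the coefficient $\max(0,1-a_{i_1}(E))$. This defines a log smooth lc pair $(W',\Theta')$ whose reduced boundary is horizontal. Its log canonical divisor is the pullback of $K_{W_{i_1}}+\Theta_{i_1}$ plus an effective divisor exceptional over $W_{i_1}$. It is pseudo-effective since $\lambda_i\to0$.

By Theorem \ref{fg} and Corollary \ref{global}(1) for $(W',\Theta')$, Lemma \ref{term} applies to $(W_{i_1},\Theta_{i_1})$ and the restriction of $A_{i_1}$. The two inequalities required there hold with $b=\lambda_i$, by restriction from the ambient MMP. So $K_{W_i}+\Theta_i$ is semiample for $i\gg0$. Then
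$$a_i(E)=a_{i_1}(E)+\sigma_E(K_{W_{i_1}}+\Theta_{i_1})$$
for all $E$, independently of $i$. Hence the flips are disjoint from the transform of $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
We use induction on $n$, the case $n=1$ being trivial. Pass to a log resolution with the positive part of the crepant boundary. Then $(X,\Delta)$ is log smooth and $S=\lfloor\Delta\rfloor$ is horizontal. We may assume that $L=K_X+\Delta$ is pseudo-effective, and hence generically good. By Corollary \ref{global}(2), it suffices to verify $(*)$ over each $V^\sharp$.

Run an MMP over $V$ with scaling of an ample $A'$. By Theorem \ref{special}, we can choose $i$ such that all later steps, if there are any, are isomorphisms near $S_i$. Each step has relative Picard number one. So for every divisor $D$ there is $C$ with
$$-Ce_i(L)\le e_i(D)\le Ce_i(L).$$
Now base change to $V^\sharp$, and let $v$ be a divisorial valuation. Since sections push forward, $v(e_i(D))\le\sigma_v(D)$.

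If $v(S_i)=0$, then $v(S)=v(e_i(S))\le C\sigma_v(L)$.

If $v(S_i)>0$, the later steps are isomorphisms near the center of $v$. By Proposition \ref{mmp}, $\sigma_v(L+bA')=v(e_i(L+bA'))$ for all small rational $b>0$. Lemma \ref{lip}(2) then gives $\sigma_v(L)=v(e_i(L))$. Therefore
$$\sigma_v(A+\mu L)\ge v(e_i(A+\mu L))\ge(\mu-C)\sigma_v(L)$$
when $A$ is a multiple of $A'$. Any other ample $A$ is handled by a multiple $cA'$ with $cA'-A$ ample. This proves $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The MMP exists by Proposition \ref{mmp}. If $L=K_X+\Delta$ is not pseudo-effective, the $\lambda_i$ are bounded away from zero. So the MMP terminates, necessarily with a Mori fiber space. This proves (2).

Suppose that $L$ is pseudo-effective. Subtract from $\Delta$ a small multiple of each of the finitely many closed fibers containing an lc center. This affects neither the MMP nor semiampleness over $V$, and afterwards all lc centers are horizontal. By Theorem \ref{fg}, and by Corollary \ref{global}(1) on a log resolution, Lemma \ref{term} applies to $(X,\Delta)$ and $A$.

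No Mori fiber space can occur. So by Proposition \ref{mmp} there is a first $i$ with $\lambda_i<b_0$. Apply Lemma \ref{term} with a positive rational $b\in[\lambda_i,b_0)$. It shows that $L_i$ is semiample, so the MMP ends with the good minimal model $(X_i,\Delta_i)$. This proves (1).

If the generic fiber is klt, then $S=0$ on the log resolution. In that case Corollary \ref{global} applies directly, and only a good minimal model of the geometric generic fiber is used.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ss}]
The pair $(X,0)$ is log smooth and klt, so Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BP10]{BP10} B. Berndtsson and M. P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.

\bibitem[BMP+23]{BMP23} B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES \textbf{138} (2023).

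\bibitem[BMP+24]{BMP24} B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Test ideals in mixed characteristic: a unified theory up to perturbation}, arXiv:2401.00615.

\bibitem[BS17]{BS17} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017).

\bibitem[Bir12]{Bir12} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BL21]{BL21} H. Blum and Y. Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[CL13]{CL13} A. Corti and V. Lazi\'c, \emph{New outlook on the minimal model program, II}, Math. Ann. \textbf{356} (2013).

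\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[EP23]{EP23} S. Ejiri and Zs. Patakfalvi, \emph{The Demailly--Peternell--Schneider conjecture is true in positive characteristic}, preprint, 2023.

\bibitem[Fuj07]{Fuj07} O. Fujino, \emph{Special termination and reduction to pl flips}, in Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007.

\bibitem[HW20]{HW20} C. Hacon and J. Witaszek, \emph{On the relative Minimal Model Program for fourfolds in positive and mixed characteristic}, arXiv:2009.02631.

\bibitem[HX13]{HX13} C. Hacon and C. Xu, \emph{Existence of log canonical closures}, Invent. Math. \textbf{192} (2013).

\bibitem[Kee99]{Kee99} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. \textbf{149} (1999).

\bibitem[KMM94]{KMM94} S. Keel, K. Matsuki and J. McKernan, \emph{Log abundance theorem for threefolds}, Duke Math. J. \textbf{75} (1994); corrections, \textbf{122} (2004).

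\bibitem[Kel03]{Kel03} D. Keeler, \emph{Ample filters of invertible sheaves}, J. Algebra \textbf{259} (2003).

\bibitem[K+92]{K92} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem[Kol12]{Kol12} J. Koll\'ar, \emph{Quotients by finite equivalence relations}, with an appendix by C. Raicu, in Current developments in algebraic geometry, Cambridge Univ. Press, 2012; arXiv:0812.3608.

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprint, 2026, github.com/openai/math.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{Log abundance in characteristic zero}, preprint, 2026, github.com/openai/math.

\bibitem[TY20]{TY20} T. Takamatsu and S. Yoshikawa, \emph{Minimal model program for semi-stable threefolds in mixed characteristic}, arXiv:2012.07324.

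\bibitem[Wal23]{Wal23} J. Waldron, \emph{Mori fibre spaces for 3-folds over imperfect fields}, arXiv:2303.00615.

\bibitem[Wal26]{Wal26} J. Waldron, \emph{The cone theorem for effective fourfold pairs in characteristic $p>5$}, arXiv:2608.14236.

\bibitem[XX21]{XX21} L. Xie and Q. Xue, \emph{On the termination of the MMP for semi-stable fourfolds in mixed characteristic}, arXiv:2110.03115.

\bibitem[XZ21]{XZ21} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021).

\end{thebibliography}

\end{document}
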